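\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}{Theorem}
\newtheorem{lettercor}[letterthm]{Corollary}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Act}{\operatorname{Act}}
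\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
{\LARGE\bf Nonclassification of strictly outer actions\\[0.5ex] of nonamenable locally compact groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove the converse of Ocneanu's uniqueness theorem for all locally compact second countable groups. If such a group $G$ is nonamenable, then its strictly outer actions on the hyperfinite II$_1$ factor fall into continuum many cocycle conjugacy classes. Moreover, cocycle conjugacy of these actions is complete analytic and is not classifiable by countable structures. The same holds on every injective factor with separable predual that is not of type I. We deduce these results from a rigidity theorem, which recovers a measure preserving action of $G \times \Lambda$, with $\Lambda$ locally finite, from the outer conjugacy class of an associated action of $G$.
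\end{abstract}

\section{Introduction}

An action of a locally compact second countable (lcsc) group $G$ on a factor $M$ is called \emph{strictly outer} if $M' \cap (M \rtimes G) = \C 1$. For discrete groups, this is the usual notion of an outer action. Every lcsc group has a strictly outer action on the hyperfinite II$_1$ factor $R$, see \cite{Vae05}. A basic problem is to decide for which groups this action is unique up to cocycle conjugacy.

Following the work of Connes \cite{Con75} and Jones \cite{Jon80}, uniqueness was established by Ocneanu \cite{Ocn85} for all countable amenable groups. Beyond the discrete case, it is known for compact groups \cite{MT07}. Very recently, it was proven for $G = \R$ by Houdayer and Marrakchi \cite{HM26}, and for amenable groups with a compact open subgroup by Nishihara \cite{Nis26}.

For \emph{countable} groups, amenability is also necessary. Jones \cite{Jon83} found two outer actions of any nonamenable countable group that are not cocycle conjugate. Popa \cite{Pop06a} obtained uncountably many when the group has an infinite normal subgroup with the relative property~(T). Brothier and Vaes \cite[Theorem B]{BV15} did so for every nonamenable countable group, by encoding a torsion-free amenable group into the action. These theorems do not apply to groups such as $\mathrm{SL}_2(\R)$ or $\mathrm{SL}_3(\mathbb{Q}_p)$. To our knowledge, the converse of the uniqueness theorem has not been established for general lcsc groups.

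We prove this converse for every lcsc group, in a strong form. Our first result provides an explicit family of actions together with its complete classification. All von Neumann algebras in this paper have a separable predual. The equivalence relations between actions are defined in Section \ref{sec.actions}.

\begin{letterthm}\label{thm.A}
Let $G$ be a nonamenable lcsc group. There are strictly outer actions $\al^a$ of $G$ on $R$, indexed by the sequences $a \in [1/3,1/2]^\N$, such that for all $a,b$ and every injective factor $Q$, the following statements are equivalent.
\begin{enumerate}
\item $\sum_n (a_n - b_n)^2 < +\infty$.
\item The actions $\al^a$ and $\al^b$ are conjugate.
\item The actions $\al^a \ot \id_Q$ and $\al^b \ot \id_Q$ are cocycle conjugate.
\item There is a $\phi \in \Aut(G)$ such that $\al^a \ot \id_Q$ and $(\al^b \circ \phi) \ot \id_Q$ are outer conjugate.
\end{enumerate}
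\end{letterthm}

The same construction can also encode a group.

\begin{letterthm}\label{thm.B}
Let $G$ be a nonamenable lcsc group. To every countably infinite, locally finite group $\Lambda$, one can associate a strictly outer action $\al^\Lambda$ of $G$ on $R$ such that each of the statements 2, 3 and 4 of Theorem \ref{thm.A} holds for $\al^{\Lambda_1}$ and $\al^{\Lambda_2}$ if and only if $\Lambda_1 \cong \Lambda_2$.
\end{letterthm}

The two families give two different obstructions to classification.

\begin{lettercor}\label{cor.C}
Let $G$ be a nonamenable lcsc group and $Q$ an injective factor that is not of type~I. Cocycle conjugacy of strictly outer actions of $G$ on $Q$ is not classifiable by countable structures. Also, isomorphism of countable graphs is Borel reducible to it. In particular, cocycle conjugacy of actions of $G$ on $Q$ is a complete analytic relation.
\end{lettercor}

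We do not consider the uniqueness problem for general amenable groups. However, Theorem \ref{thm.A} and \cite{Nis26} together give a full answer when $G$ has a compact open subgroup, and thus when $G$ is totally disconnected: such a group has a unique strictly outer action on $R$, up to cocycle conjugacy, if and only if it is amenable.

Theorems \ref{thm.A} and \ref{thm.B} are proven in Section \ref{sec.proofs}, as consequences of the rigidity result in Theorem \ref{thm.rigidity}. We start from a probability measure preserving (pmp) action $G \times \Lambda \actson Z$ and let $G$ act on $(L^\infty(Z) \ovt B) \rtimes \Lambda$, where $B$ is a noncommutative Bernoulli shift of $\Lambda$ on which $G$ acts trivially. The idea of adding such an algebra $B$, and of locating it by means of central sequences and spectral gap, is due to Brothier and Vaes \cite{BV15}. It builds on the invariant of \cite{Jon83} and on Popa's spectral gap rigidity \cite{Pop08}.

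We make two changes to their construction. First, we take $\Lambda$ locally finite. Then $B$ has finite index subfactors that almost commute with any given finite set, and we only have to test the action on finitely many elements of $G$. This is why the topology of $G$ causes no difficulties. Second, the relative commutant of $B$ is the \emph{abelian} algebra $L^\infty(Z)$. Once $B$ has been located, inner perturbations become invisible on $L^\infty(Z)$. We thus recover the entire action $G \times \Lambda \actson Z$, and not only the group $\Lambda$.

\section{Preliminaries}

\subsection{Conjugacy, cocycle conjugacy and outer conjugacy}\label{sec.actions}

An action of an lcsc group $G$ on a von Neumann algebra $M$ is a continuous homomorphism $G \to \Aut(M)$. These actions form a Polish space $\Act(G,M)$. Two actions $\al^i \in \Act(G,M_i)$ are \emph{outer conjugate} if there are a $*$-isomorphism $\theta : M_1 \to M_2$ and unitaries $w_g \in M_2$ with
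\begin{equation}\label{eq.outer}
\theta \circ \al^1_g \circ \theta^{-1} = \Ad w_g \circ \al^2_g \quad\text{for all $g \in G$.}
\end{equation}
No regularity of $g \mapsto w_g$ is required. The actions are \emph{cocycle conjugate} if $w$ can be chosen to be a strongly continuous $1$-cocycle for $\al^2$. They are \emph{conjugate} if we can take $w_g = 1$.

The following lemma will reduce all our questions to the II$_1$ case.

\begin{lemma}\label{lem.reduction}
Let $\al^i$ be actions of a countable group $G_0$ on II$_1$ factors $M_i$ and let $Q_i$ be injective factors, $i=1,2$. If the actions $\al^i \ot \id_{Q_i}$ are outer conjugate, then so are the actions $\al^i \ot \id_R$.
\end{lemma}
\begin{proof}
Put $R_\infty = R \ovt B(\ell^2(\N))$. We may replace $Q_i$ by $Q_i \ovt R_\infty$. The continuous core $c(Q_i)$ is then injective and of type II$_\infty$. By \cite{Con76}, it is of the form $L^\infty(Y_i) \ovt R_\infty$.

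The core of $M_i \ovt Q_i$ is $M_i \ovt c(Q_i)$. The canonical extension of isomorphisms to the cores is functorial, sends inner automorphisms to inner automorphisms, and sends $\al^i_g \ot \id$ to $\al^i_g \ot \id$. So the actions $\al^i \ot \id$ on $M_i \ovt L^\infty(Y_i) \ovt R_\infty$ are outer conjugate. We identify the centers by means of this outer conjugacy and disintegrate. Because $G_0$ is countable, almost every fiber provides an outer conjugacy $\theta : M_1 \ovt R_\infty \to M_2 \ovt R_\infty$.

After composing $\theta$ with a trace scaling automorphism of $R_\infty$ and with an inner automorphism, we may assume that $\theta(e) = e$, where $e = 1 \ot 1 \ot e_{11}$. Both actions fix $e$, so the unitaries $w_g$ in \eqref{eq.outer} commute with $e$. It remains to cut down by $e$.
\end{proof}

\subsection{Intertwining bimodules}\label{sec.bimodules}

Let $N$ and $B$ be II$_1$ subfactors of a II$_1$ factor $(M,\tau)$. We use the following consequence of Popa's intertwining theorem \cite[Theorem 2.1 and Corollary 2.3]{Pop06b}. If $\|E_B(x)\|_2 \geq 1/2$ for all $x \in \cU(N)$, then $L^2(M)$ contains a nonzero $N$-$B$-subbimodule of finite right $B$-dimension.

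An $N$-$B$-bimodule $\cK$ of finite right dimension is isomorphic with $p(\C^n \ot L^2(B))$, where $p \in M_n(B)$ is a projection and the left action is given by a unital normal $*$-homomorphism $\psi : N \to pM_n(B)p$. It is irreducible if and only if $\psi(N)' \cap pM_n(B)p = \C p$. When $\{0\} \neq \cK \subset L^2(M)$, the vectors $p(e_j \ot 1)$ form a nonzero row $\xi = \xi p$ with entries in $L^2(M)$ such that $b \xi = \xi \psi(b)$ for all $b \in N$. The polar part of $\xi$ is a nonzero element of $M_{1,n}(M)p$ satisfying the same relation.

A bimodule has \emph{finite index} if its left and right dimensions are both finite. Such bimodules are finite direct sums of irreducible ones. They are stable under relative tensor products and satisfy Frobenius reciprocity.

\subsection{Gaussian actions}\label{sec.gaussian}

Let $\pi$ be a continuous orthogonal representation of an lcsc group $H$ on a separable real Hilbert space $\cH$. For the associated Gaussian action $H \actson (Z,\zeta)$, the algebra $L^\infty(Z)$ is generated by unitaries $W(\xi)$, $\xi \in \cH$, satisfying
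$$W(\xi + \eta) = W(\xi) W(\eta) \;\; , \quad \int_Z W(\xi) \, d\zeta = \exp(-\|\xi\|^2/2) \;\; , \quad h \cdot W(\xi) = W(\pi(h)\xi) \; .$$
The representation of $H$ on $L^2(Z) \ominus \C 1$ is the direct sum over $k \geq 1$ of the $k$-th symmetric tensor powers of the complexification of $\pi$. In particular, a closed subgroup acts ergodically if it has no nonzero finite dimensional invariant subspace in $\cH$. Direct sums of representations correspond to diagonal products of actions.

\section{Construction of strictly outer actions}

Fix a nonamenable lcsc group $G$. Given a countable group $\Lambda$ and a pmp action $G \times \Lambda \actson (Z,\zeta)$ on a standard probability space, we write $A = L^\infty(Z)$. We denote by $\be$ and $\si$ the commuting actions of $G$ and $\Lambda$ on $A$ and on $L^2(Z)$.

\begin{definition}\label{def.admissible}
We call the action $G \times \Lambda \actson (Z,\zeta)$ \emph{admissible} if $\Lambda$ is infinite and locally finite, and if the following conditions hold for some $\kappa > 0$ and finite sets $F \subset G$ and $E \subset A$.
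\begin{enumerate}
\item The action of $G \times \Lambda$ is essentially free and the action of $\Lambda$ is ergodic.
\item $\sum_{g \in F} \|\be_g(\xi) - \xi\|_2^2 \geq \kappa \|\xi\|_2^2$ for all $\xi \in L^2(Z) \ominus \C 1$.
\item $\sum_{a \in E} \|\si_s(a) - a\|_2^2 \geq \kappa$ for all $s \in \Lambda \setminus \{e\}$.
\end{enumerate}
\end{definition}

Admissibility is preserved when we compose $\be$ with an automorphism of $G$. The next proposition is the only place where nonamenability is used.

\begin{proposition}\label{prop.gaussian}
Let $\Lambda$ be a countably infinite, locally finite group. Let $\rho$ be an orthogonal representation of $\Lambda$ on a separable real Hilbert space $\cH_\rho$, without nonzero finite dimensional invariant subspaces. Assume that there is a unit vector $\eta \in \cH_\rho$ with $\langle \rho(s)\eta,\eta\rangle \leq 1/2$ for all $s \neq e$. Then the Gaussian action $G \times \Lambda \actson Z_\rho$ associated with
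$$\pi(g,s) = \lambda(g) \ot \rho(s) \ot 1 \quad\text{on}\quad L^2_\R(G) \ot \cH_\rho \ot \ell^2_\R(\N)$$
is admissible. Here $\lambda$ denotes the left regular representation.
\end{proposition}
\begin{proof}
1.\ Ergodicity of $\Lambda$ follows from Section \ref{sec.gaussian}. The representation $\lambda \ot \rho$ of $G \times \Lambda$ is faithful, so that its Gaussian action on $L^\infty(Z_0)$ is faithful. By \cite{Var63}, we may assume that $Z_0$ is a compact metric space on which the action is continuous. We may also assume that the measure has full support. We have $Z_\rho = Z_0^\N$, and almost every sequence in $Z_0^\N$ is dense in $Z_0$. A group element that fixes such a sequence acts trivially on $Z_0$, and is therefore trivial.

2.\ We claim that there are a finite set $F \subset G$ and a $\kappa > 0$ such that
\begin{equation}\label{eq.gap}
\sum_{g \in F} \|\lambda(g)\xi - \xi\|^2 \geq \kappa \|\xi\|^2 \quad\text{for all $\xi \in L^2(G)$.}
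\end{equation}
Otherwise, we find a net of unit vectors $\xi_i$ with $\|\lambda(g)\xi_i - \xi_i\| \to 0$ for every $g \in G$. A weak$^*$ limit point of $|\xi_i|^2$ is then a left invariant mean on $L^\infty(G)$, contradicting nonamenability. The inequality \eqref{eq.gap} passes to multiples of $\lambda$ and to their subrepresentations. By Fell's absorption principle, the representation of $G$ on $L^2(Z_\rho) \ominus \C 1$ is of this form.

3.\ Choose a unit vector $\xi_0 \in L^2_\R(G)$ and put $\xi = \xi_0 \ot \eta \ot \delta_1$. For $s \neq e$, we have $\|\pi(e,s)\xi - \xi\|^2 \geq 1$. Hence $\|\si_s(W(\xi)) - W(\xi)\|_2^2 \geq 2 - 2\exp(-1/2)$. So we can take $E = \{W(\xi)\}$, after decreasing $\kappa$ if necessary.
\end{proof}

Now fix any admissible action. Let $\Lambda$ act on $I = \Lambda \sqcup \N$, by left translation on $\Lambda$ and trivially on $\N$. Denote by $\gamma$ the resulting action on the II$_1$ factor $B = M_2(\C)^{\ot I}$. It is outer, because every $s \neq e$ moves infinitely many points of $I$. Define
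\begin{equation}\label{eq.construction}
M = (A \ovt B) \rtimes_{\si \ot \gamma} \Lambda \quad\text{and}\quad \al_g\bigl((a \ot b)u_s\bigr) = (\be_g(a) \ot b) u_s \; .
\end{equation}
We call $\al$ the \emph{associated action} of $G$. Since $I \sqcup \N \cong I$ as $\Lambda$-sets, $\al \ot \id_R$ is conjugate to $\al$. Since $\si$ is free and $\gamma$ is outer, comparing Fourier coefficients gives
\begin{equation}\label{eq.commutants}
A' \cap M = A \ovt B \quad\text{and}\quad B' \cap M = A \; .
\end{equation}

\begin{proposition}\label{prop.strictly-outer}
We have $M \cong R$. For every factor $Q$, the action $\al \ot \id_Q$ is strictly outer.
\end{proposition}
\begin{proof}
By \eqref{eq.commutants} and the ergodicity of $\si$, the algebra $M$ is a II$_1$ factor. It is injective because $\Lambda$ is amenable. So $M \cong R$ by \cite{Con76}.

Write $H = G \times \Lambda$ and $D = B(L^2(B))$. Then $M \rtimes G = (A \ovt B) \rtimes H$. The action of $H$ on $B$ is implemented by a unitary representation on $L^2(B)$. Therefore,
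$$(A \ovt B) \rtimes H \;\subset\; (A \ovt D) \rtimes H \;\cong\; (A \rtimes H) \ovt D \; ,$$
where the isomorphism is the identity on $A \ovt D$. As $H$ acts essentially freely, $A$ is maximal abelian in $A \rtimes H$, see \cite{Sau77}. So every $x \in (A \ovt B) \rtimes H$ that commutes with $A$ belongs to $A \ovt D$. Such an $x$ is fixed by the dual coaction of $H$ and thus lies in $A \ovt B$. It follows that $M' \cap (M \rtimes G) = M' \cap M = \C 1$. Finally, $(M \ovt Q) \rtimes G = (M \rtimes G) \ovt Q$, which gives the statement for arbitrary $Q$.
\end{proof}

A bounded sequence $x_n \in M$ is \emph{central} if $\|x_n y - y x_n\|_2 \to 0$ for all $y \in M$. The following lemma shows how central sequences detect the position of $B$.

\begin{lemma}\label{lem.central}
With the notation above, the following holds.
\begin{enumerate}
\item There are finite index subfactors $N_n \subset B$ such that every sequence of unitaries $x_n \in N_n$ is central in $M$.
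\item If $x_n \in M$ is a central sequence and $\|\al_g(x_n) - x_n\|_2 \to 0$ for all $g \in F$, then $\|x_n - E_B(x_n)\|_2 \to 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ Write $\Lambda$ as an increasing union of finite subgroups $\Lambda_n$ and put $I_n = \Lambda_n \sqcup \{1,\ldots,n\}$. The finite group $\Lambda_n$ acts outerly on $M_2(\C)^{\ot (I \setminus I_n)}$. Its fixed point algebra $N_n$ is therefore a finite index subfactor of $B$. It commutes with $(A \ovt M_2(\C)^{\ot I_n}) \rtimes \Lambda_n$. These last algebras increase and their union is $\|\cdot\|_2$-dense in $M$.

2.\ Put $P = B \rtimes \Lambda$. On $L^2(M) = L^2(Z) \ot L^2(P)$, we have $\al_g = \be_g \ot 1$. By condition 2 in Definition \ref{def.admissible},
$$\kappa \|x - E_P(x)\|_2^2 \leq \sum_{g \in F} \|\al_g(x) - x\|_2^2 \quad\text{for all $x \in M$.}$$
So $\|x_n - E_P(x_n)\|_2 \to 0$, and $E_P(x_n)$ is again central. For $y = \sum_s b_s u_s \in P$, condition 3 gives
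$$\sum_{a \in E} \|ay - ya\|_2^2 = \sum_{s \in \Lambda} \|b_s\|_2^2 \sum_{a \in E} \|a - \si_s(a)\|_2^2 \geq \kappa \|y - E_B(y)\|_2^2 \; .$$
We conclude by taking $y = E_P(x_n)$.
\end{proof}

\section{Rigidity under outer conjugacy}

\begin{theorem}\label{thm.rigidity}
For $i = 1,2$, let $G \times \Lambda_i \actson (Z_i,\zeta_i)$ be admissible actions, with associated actions $\al^i$ of $G$ on $M_i$. The following statements are equivalent.
\begin{enumerate}
\item There are a group isomorphism $\delta : \Lambda_1 \to \Lambda_2$ and a trace preserving $*$-isomorphism $\theta : A_1 \to A_2$ with $\theta \circ \be^1_g = \be^2_g \circ \theta$ and $\theta \circ \si^1_s = \si^2_{\delta(s)} \circ \theta$ for all $g \in G$ and $s \in \Lambda_1$.
\item The actions $\al^1$ and $\al^2$ are conjugate.
\item There are injective factors $Q_1, Q_2$ such that $\al^1 \ot \id_{Q_1}$ and $\al^2 \ot \id_{Q_2}$ are outer conjugate.
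\end{enumerate}
\end{theorem}

The implications $1 \Rightarrow 2 \Rightarrow 3$ are clear from the construction. For the rest of this section, we assume that 3 holds.

Choose a countable dense subgroup $G_0 \subset G$ that contains the finite sets $F_1$ and $F_2$ of Definition \ref{def.admissible}. By Lemma \ref{lem.reduction}, and because $\al^i \ot \id_R$ is conjugate to $\al^i$, the restrictions of $\al^1$ and $\al^2$ to $G_0$ are outer conjugate. We use an outer conjugacy to identify $M = M_1 = M_2$. We then have unitaries $w_g \in M$ with
\begin{equation}\label{eq.wg}
\al^1_g = \Ad w_g \circ \al^2_g \quad\text{for all $g \in G_0$.}
\end{equation}
In three lemmas, we prove that $B_1$ and $B_2$ are unitarily conjugate.

\subsection{Locating the Bernoulli subfactor}

\begin{lemma}\label{lem.finite-index}
The space $L^2(M)$ contains an irreducible $B_1$-$B_2$-subbimodule of finite index.
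\end{lemma}
\begin{proof}
Take $N_n \subset B_1$ as in Lemma \ref{lem.central}. Any sequence of unitaries $x_n \in N_n$ is central and is fixed by $\al^1$. For $g \in F_2$, we get from \eqref{eq.wg} that
$$\|\al^2_g(x_n) - x_n\|_2 = \|w_g^* x_n w_g - x_n\|_2 \to 0 \; .$$
By Lemma \ref{lem.central}, $\|x_n - E_{B_2}(x_n)\|_2 \to 0$. Since the sequence was arbitrary, there is an $n$ such that $\|E_{B_2}(x)\|_2 \geq 1/2$ for all $x \in \cU(N_n)$. So there is a nonzero $N_n$-$B_2$-subbimodule $\cK_0 \subset L^2(M)$ of finite right dimension. By \cite{PP86}, $B_1$ is finitely generated as a right $N_n$-module. The closed linear span of $B_1 \cK_0$ is thus a $B_1$-$B_2$-subbimodule of finite right dimension.

The closed linear span of all $B_1$-$B_2$-subbimodules of finite right dimension is invariant under left multiplication by the normalizer of $B_1$ and under right multiplication by the normalizer of $B_2$. Each of these normalizers generates the factor $M$. So this span equals $L^2(M)$.

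Exchanging the two actions and taking adjoints, we also find a nonzero $B_1$-$B_2$-subbimodule $\cK_1$ of finite left dimension. By the previous paragraph, it is not orthogonal to some $B_1$-$B_2$-subbimodule $\cK_2$ of finite right dimension. The polar part of the orthogonal projection $\cK_1 \to \cK_2$ identifies a nonzero subbimodule of $\cK_1$ with a subbimodule of $\cK_2$. This bimodule has finite index, and we take one of its irreducible summands.
\end{proof}

Fix such a subbimodule $\cK$, described by $\psi : B_1 \to pM_n(B_2)p$ as in Section \ref{sec.bimodules}. We view $M$ as the diagonal subalgebra $1 \ot M$ of $M_n(M)$, and we apply automorphisms to matrices entrywise. Define
$$V = \{ v \in M_{1,n}(M)p \mid bv = v\psi(b) \text{ for all } b \in B_1\} \quad\text{and}\quad C = \psi(B_1)' \cap pM_n(M)p \; .$$
Then $V$ is a nonzero, weakly closed $A_1$-$C$-bimodule that contains the polar parts of its elements. We have $V^*V \subset C$ and $A_2 p \subset C$. By \eqref{eq.commutants}, also $VV^* \subset A_1$.

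\begin{lemma}\label{lem.onto}
The homomorphism $\psi$ is surjective and $C = A_2 p$.
\end{lemma}
\begin{proof}
Let $S$ be the set of all $t \in \Lambda_2$ for which there is a nonzero $y \in pM_n(B_2)\gamma^2_t(p)$ with $\psi(b) y = y \gamma^2_t(\psi(b))$ for all $b \in B_1$. If $t \in S$, the irreducible bimodules defined by $\psi$ and by $\gamma^2_t \circ \psi$ are isomorphic. By Frobenius reciprocity, the $B_2$-bimodule defined by $\gamma^2_t$ is then contained in the finite index bimodule $\overline{\cK} \ot_{B_1} \cK$. Since $\gamma^2$ is outer, distinct $t$ give nonisomorphic irreducible bimodules. So $S$ is finite.

Let $x \in C$ have Fourier decomposition $x = \sum_t x_t u^2_t$, with $x_t \in A_2 \ovt M_n(B_2)$. Then $\psi(b) x_t = x_t \gamma^2_t(\psi(b))$ for all $b \in B_1$. Slicing with normal functionals on $A_2$, we find that $x_t = 0$ for $t \notin S$ and that $x_e \in A_2 p$.

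Because $\Lambda_2$ acts essentially freely, $1$ is a countable sum of projections $z \in A_2$ satisfying $z \si^2_t(z) = 0$ for all $t \in S \setminus \{e\}$. For each of them, $zCz = A_2 zp$. For at least one of them, $Vz \neq \{0\}$. Take a nonzero partial isometry $v \in Vz$. After making $z$ smaller, we have $v^*v = zp$. Put $q = vv^* \in A_1$.

The $*$-isomorphism $\Psi : qMq \to zp M_n(M) zp : \Psi(x) = v^* x v$ sends $B_1 q$ onto $\psi(B_1) z$. Taking relative commutants, it sends $A_1 q$ onto $zCz = A_2 zp$. Taking relative commutants once more and using \eqref{eq.commutants}, we get
$$\Psi(A_1 q \ovt B_1) = A_2 z \ovt pM_n(B_2)p \; .$$
The left hand side is generated by $\Psi(A_1 q)$ and $\Psi(B_1 q)$, so that it equals $A_2 z \ovt \psi(B_1)$. Hence $\psi$ is surjective. It follows that $C = (B_2' \cap M)p = A_2 p$.
\end{proof}

\begin{lemma}\label{lem.unitary}
There is a unitary $u \in M$ with $u^* B_1 u = B_2$.
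\end{lemma}
\begin{proof}
For $g \in G_0$ and $v \in V$, put $v_g = w_g \al^2_g(v)$. Since $\al^i$ is the identity on $B_i$, we have for all $b \in B_1$,
$$b v_g = \al^1_g(b) w_g \al^2_g(v) = w_g \al^2_g(bv) = v_g \psi(b) \; .$$
So $v_g \in V$. Moreover, $v_g v_g^* = \al^1_g(vv^*)$ and $v_g^* v_g = \al^2_g(v^*v)$. The supremum of the left supports of the elements of $V$ is therefore a nonzero $G_0$-invariant projection in $A_1$. By condition 2 in Definition \ref{def.admissible}, it equals $1$. In the same way, using that $C = A_2 p$, the supremum of the right supports equals $p$.

Take a maximal family of nonzero partial isometries in $V$ with mutually orthogonal left supports and mutually orthogonal right supports. Let $v \in V$ be its sum. By maximality, $(1 - vv^*) V (p - v^*v) = \{0\}$. Let $y \in V$. Since $yv^*$ belongs to the abelian algebra $A_1$, we also have
$$(1 - vv^*) \, y v^* v = yv^* (1 - vv^*) v = 0 \; .$$
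Hence $(1 - vv^*)V = \{0\}$, so that $vv^* = 1$. Since $v^*y$ belongs to the abelian algebra $C$, we next find that
$$y(p - v^*v) = v \, v^*y \, (p - v^*v) = v(p - v^*v) \, v^*y = 0 \; .$$
Hence $v^*v = p$. In particular, $(\Tr \ot \tau)(p) = 1$. We can thus choose $r \in M_{n,1}(B_2)$ with $rr^* = p$ and $r^*r = 1$. Then $u = vr$ is a unitary in $M$ and $u^* B_1 u = r^* \psi(B_1) r = B_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.rigidity}}

\begin{proof}[Proof of $3 \Rightarrow 1$]
Composing an outer conjugacy with an inner automorphism gives another outer conjugacy. By Lemma \ref{lem.unitary}, we may therefore assume that \eqref{eq.wg} holds and that $B_1 = B_2 = B$. By \eqref{eq.commutants}, also $A_1 = A_2 = A$. This identification is trace preserving, because $M$ has a unique trace.

Both actions are the identity on $B$, so that $w_g \in B' \cap M = A$. As $A$ is abelian, \eqref{eq.wg} implies that $\be^1_g = \be^2_g$ for all $g \in G_0$. By continuity, this holds for all $g \in G$.

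Fix $s \in \Lambda_1$ and write $u^1_s = \sum_t x_t u^2_t$ with $x_t \in A \ovt B$. Then $\gamma^1_s(b) x_t = x_t \gamma^2_t(b)$ for all $b \in B$. If $x_t \neq 0$, slicing shows that $\gamma^1_s$ and $\gamma^2_t$ have the same class in $\operatorname{Out}(B)$. This can happen for only one $t$, which we denote by $\delta(s)$. The map $\delta$ is a homomorphism, and it is bijective by symmetry. Finally, $u^1_s = x u^2_{\delta(s)}$ for a unitary $x \in A \ovt B$. Since $x$ commutes with $A$, we conclude that $\si^1_s = \si^2_{\delta(s)}$.
\end{proof}

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}, and of Corollary \ref{cor.C}}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Let $p_1 < p_2 < \cdots$ be the prime numbers and put $\Lambda = \bigoplus_n \Z/p_n\Z$. Its dual is $K = \prod_n K_n$, where $K_n$ is cyclic of order $p_n$. Let $m_n$ be the uniform probability measure on $K_n$. For $c \in (0,1/2]^\N$, define the probability measure
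$$\nu_c = \prod_n \bigl(c_n \delta_1 + (1 - c_n) m_n\bigr) \quad\text{on $K$.}$$
It is nonatomic, because all atoms of all marginals have mass at most $3/4$. Every automorphism of $\Lambda$ preserves each summand $\Z/p_n\Z$. So $\nu_c$ is invariant under $\Aut(\Lambda)$, and in particular under inversion. We also have
\begin{equation}\label{eq.fourier}
\int_K \chi(s) \, d\nu_c(\chi) = \prod_{n \,:\, s_n \neq 0} c_n \quad\text{and thus}\quad \nu_c^{\ast k} = \nu_{c^k} \; , \quad\text{where $c^k = (c_n^k)_n$.}
\end{equation}

For $a \in [1/3,1/2]^\N$, let $\rho_a$ be the representation of $\Lambda$ by multiplication operators on the real Hilbert space
$$\{\xi \in L^2(K,\nu_a) \mid \xi(\chi^{-1}) = \overline{\xi(\chi)} \text{ for a.e.\ } \chi\} \; .$$
Its complexification is $L^2(K,\nu_a)$. By \eqref{eq.fourier} and because $\nu_a$ is nonatomic, Proposition \ref{prop.gaussian} applies with $\eta = 1$. We define $\al^a$ as the action associated with $G \times \Lambda \actson Z_{\rho_a}$. By Proposition \ref{prop.strictly-outer}, it is a strictly outer action on $R$.

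The $n$-th marginal of $\nu_a$ gives mass $q_n(a) = a_n + (1 - a_n)/p_n \in [1/3,3/4]$ to the identity and is uniform elsewhere. Since $q_n(a) - q_n(b) = (1 - 1/p_n)(a_n - b_n)$, the squared Hellinger distance between the $n$-th marginals of $\nu_a$ and $\nu_b$ is comparable to $(a_n - b_n)^2$, uniformly in $n$. By Kakutani's theorem \cite{Kak48}, $\nu_a$ and $\nu_b$ are equivalent if $\sum_n (a_n - b_n)^2 < +\infty$, and they are singular otherwise.

$1 \Rightarrow 2$. Multiplication by $(d\nu_a/d\nu_b)^{1/2}$ is an orthogonal equivalence between $\rho_a$ and $\rho_b$. So the Gaussian actions of $G \times \Lambda$ are conjugate, and so are $\al^a$ and $\al^b$.

The implications $2 \Rightarrow 3 \Rightarrow 4$ are immediate.

$4 \Rightarrow 1$. The action $\al^b \circ \phi$ is associated with an admissible action on $Z_{\rho_b}$ whose restriction to $\Lambda$ is unchanged. By Theorem \ref{thm.rigidity}, the representations of $\Lambda$ on $L^2(Z_{\rho_a}) \ominus \C 1$ and on $L^2(Z_{\rho_b}) \ominus \C 1$ are equivalent up to an automorphism of $\Lambda$. In the first one, $\nu_a$ occurs as a spectral measure. In the second one, every spectral measure is absolutely continuous with respect to $\sum_{k \geq 1} 2^{-k} \nu_b^{\ast k}$. Since $\nu_a$ is invariant under $\Aut(\Lambda)$, we get
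$$\nu_a \ll \sum_{k \geq 1} 2^{-k} \nu_{b^k} \; .$$
Let $\Omega$ be the set of all $\chi \in K$ for which $\{n \mid \chi_n = 1\}$ has lower density at least $1/3$. By the strong law of large numbers, $\nu_a(\Omega) = 1$. For $k \geq 2$, we have $\nu_{b^k}(\{\chi \mid \chi_n = 1\}) \leq 1/4 + 1/p_n$, so that $\nu_{b^k}(\Omega) = 0$. It follows that $\nu_a \ll \nu_b$, and thus $\sum_n (a_n - b_n)^2 < +\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Apply Proposition \ref{prop.gaussian} to the regular representation of $\Lambda$ on $\ell^2_\R(\Lambda)$, with $\eta = \delta_e$. Let $\al^\Lambda$ be the associated action. It is strictly outer by Proposition \ref{prop.strictly-outer}. Isomorphic groups give conjugate actions. Conversely, statement 4 implies that $\Lambda_1 \cong \Lambda_2$, by Theorem \ref{thm.rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.C}]
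We first check that both families can be realized in a Borel way on one fixed copy of $R$. Let $X$ be either $[1/3,1/2]^\N$ or the standard Borel space of locally finite group structures on $\N$. For $x \in X$, let $(M_x,\al^x)$ be given by \eqref{eq.construction}. The factor $M_x$ is generated by the following countable family of unitaries:
\begin{itemize}
\item the $W(\xi \ot \rho(s)\eta \ot \delta_j)$, with $s \in \Lambda$, $j \in \N$ and $\xi$ in a fixed countable dense subset of $L^2_\R(G)$,
\item the Pauli matrices in each tensor factor of $B$,
\item the unitaries $u_s$, $s \in \Lambda$.
\end{itemize}
Enumerate this family as $(v_k(x))_{k \in \N}$, in a way that does not depend on $x$. For every $g \in G$ and all $*$-monomials $m,m'$ in these unitaries, the function $x \mapsto \tau(\al^x_g(m) m')$ is Borel.

Let $\widetilde{X}$ be the Borel set of all $(x,(y_k)) \in X \times \cU(R)^\N$ such that the $y_k$ generate $R$ and have the same joint $*$-moments as the $v_k(x)$. The projection $\widetilde{X} \to X$ is surjective, and its fibers are exactly the orbits of the Polish group $\Aut(R)$. By Burgess's selection theorem \cite{Bur79}, it has a Borel section. Transporting $\al^x$ along this section, we obtain a Borel map $X \to \Act(G,R)$.

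By the classification of injective factors \cite{Con76,Kri76,Haa87}, we can fix an isomorphism $R \ovt Q \cong Q$. So $x \mapsto \al^x \ot \id_Q$ defines a Borel map from $X$ to $\Act(G,Q)$. Its values are strictly outer by Proposition \ref{prop.strictly-outer}.

For $T \subset \N = \{1,2,\ldots\}$, put $a(T)_n = 1/3 + 1_T(n)/(6\sqrt{n})$. By Theorem \ref{thm.A}, the actions corresponding to $a(T)$ and $a(T')$ are cocycle conjugate if and only if $\sum_{n \in T \vartriangle T'} 1/n < +\infty$. By Hjorth's turbulence theorem \cite[Chapter 3]{Hjo00}, this equivalence relation on the subsets of $\N$ is not classifiable by countable structures. This proves the first statement.

By \cite{Mek81,FS89}, isomorphism of countable graphs is Borel reducible to isomorphism of countably infinite nilpotent groups of class $2$ and of a fixed odd prime exponent. These groups are locally finite, so that the second statement follows from Theorem \ref{thm.B}. Finally, isomorphism of countable graphs is complete analytic by \cite{FS89}, while cocycle conjugacy is analytic by its definition.
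\end{proof}

\end{document}
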